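\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\ii}{\mathrm i}
\newcommand{\oa}{\mathsf a}
\newcommand{\ob}{\mathsf b}
\newcommand{\os}{\mathsf s}
\newcommand{\ot}{\mathsf t}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Universality of the discrete ensembles]{Universality of the Discrete Orthogonal, Unitary and Symplectic Ensembles for Matrices with Independent Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

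\begin{abstract}
A matrix of independent non-negative integers labels a monomial, and the decomposition of this monomial under the unitary group defines a random partition. For geometric entries one obtains the discrete orthogonal, unitary or symplectic ensemble, according to the symmetry of the matrix. We prove that the bulk statistics, averaged over position, are the same for every entry distribution which has all moments and charges two consecutive integers. The limiting processes are given explicitly. Examples include Bernoulli entries and averages of zonal polynomials over matrices with independent entries.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
The ensembles with joint density proportional to
\[
\prod_{i<j}|x_i-x_j|^\beta\prod_i\omega(x_i),\qquad \beta=1,2,4,
\]
are universal in two senses. Their local statistics do not depend on the weight $\omega$. The same statistics also arise from matrices with independent entries of general distribution, for which no formula for the eigenvalue density is available. The second statement is the Wigner--Dyson--Mehta universality \cite{ESY,TV}.

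Discrete versions of the three ensembles arise from the Robinson--Schensted--Knuth (RSK) correspondence with geometric entries \cite{Jo,BR}. For $\beta=1,4$ and classical weights their kernels are rank one perturbations of the $\beta=2$ kernel \cite{BS,FL}, as in the continuous theory \cite{AFNM}. Li, Shen, Yu and Forrester \cite{LSYF} extended this picture to the orthogonal ensemble on the exponential lattice. They closed by asking for models underlying the ensemble, for its limiting behaviour, and for further study of the linear lattice.

Asymptotic results for discrete ensembles have so far started from an explicit weight on configurations. They include bulk universality in the weight for $\beta=2$ \cite{BKMM} and in the domain for lozenge tilings \cite{Ag}. For general $\beta$ there are global fluctuations \cite{BGG,BoGG} and edge universality \cite{GH}. Scaling limits for classical weights with $\beta=1,4$ are discussed in \cite{Ti}. We know of no discrete counterpart of the Wigner--Dyson--Mehta theorem, and our aim is to prove one.

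\subsection{Motivations and main results}
Two questions have to be answered.
\begin{enumerate}
\item What is the discrete spectrum of a matrix with independent entries? RSK is one answer, but for general entries even its limit shape is unknown. We use instead the decomposition of a polynomial ring which RSK enumerates. The two agree in law for geometric entries.
\item Which limit should be expected? The lattice spacing remains visible in the bulk, so the limits are lattice processes depending on a density.
\end{enumerate}

For the first question, fix the following data, with $N$ even if $\beta=4$, and put $n=N/\tau$.
\[
\begin{array}{c|c|c|c|c}
\beta&V&\text{group}&\text{highest weight of }\F_\lambda&(\sigma,\tau)\\ \hline
1&\mathrm{Sym}^2\C^N&U(N)&2\lambda&(2,1)\\
2&\C^N\otimes\C^N&U(N)\times U(N)&(\lambda,\lambda)&(1,1)\\
4&\Lambda^2\C^N&U(N)&(\lambda_1,\lambda_1,\lambda_2,\lambda_2,\dots)&(1,2)
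\end{array}
\]
The standard orthonormal basis $v_e$ of $V\subset\C^N\otimes\C^N$ is labelled by matrix positions $e=(a,b)$, with $a\le b$ for $\beta=1$ and $a<b$ for $\beta=4$. Give $\F=\mathrm{Sym}(V)$ the invariant inner product in which the monomials $|m\rangle=\prod_e v_e^{m_e}/\sqrt{m_e!}$ are orthonormal. Then $\F=\bigoplus_\lambda\F_\lambda$, where $\lambda$ runs over partitions with at most $n$ parts and $\F_\lambda$ is the irreducible module in the table \cite{Ho}. Let $\Pi_\lambda$ be the orthogonal projection on $\F_\lambda$.

\begin{definition}
Let the $m_e$ be independent with common law $p=(p_k)_{k\ge0}$. The \emph{discrete Wigner ensemble} is the random partition with law
\begin{equation}\label{P}
P(\lambda)=\E\,\big\|\Pi_\lambda|m\rangle\big\|^2 .
\end{equation}
Its particle configuration is $H=\{h_1>\dots>h_n\}$, where $h_i=\sigma\lambda_i+\tau(n-i)$.
\end{definition}

Up to an affine change, the $h_i$ are the eigenvalues of a Wishart matrix $A^\dagger A$ in which the entries of $A$ are independent oscillators. Such matrices of generators are a standard tool for global asymptotics \cite{Bi,BG,CNS}.

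Let $\mu$ be the mean of $p$, and put $x=\mu/(1+\mu)$ and $y=\sqrt x$. For the geometric law $p_k=(1-x)x^k$, \eqref{P} becomes
\begin{equation}\label{Q}
Q(\lambda)\propto x^{|\lambda|}\dim\F_\lambda\propto x^{|\lambda|}\prod_{i<j}
\begin{cases}h_i-h_j,&\beta=1,\\ (h_i-h_j)^2,&\beta=2,\\ (h_i-h_j)^2\big((h_i-h_j)^2-1\big),&\beta=4.\end{cases}
\end{equation}
These are the three discrete ensembles with Meixner weight.

The exponential lattice arises in the same way. Take $\beta=1$ and let $m_{ab}$ be geometric with ratio $xq^{(a+b-2)/2}$. Then \eqref{P} is proportional to the character $x^{|\lambda|}s_{2\lambda}(1,q^{1/2},\dots,q^{(N-1)/2})$. In the variables $q^{h_i/2}$ this is the ensemble of \cite[Def.~2.1]{LSYF} with weight $z^{\alpha-1}$, where $q^\alpha=x$. We work on the linear lattice $q=1$ and let the law of the entries vary.

For the second question, let $0<\rho<1$ and
\[
C_\rho(r)=1-\frac2\pi\int_0^{\pi\rho}\frac{\sin kr}{\sin k}\,dk .
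\]
Let $(s_j)_{j\in\Z}$ be the $\pm1$ valued process whose odd moments vanish and whose even moments are
\begin{equation}\label{spin}
\E\,s_{j_1}\cdots s_{j_{2k}}=\Pf\big[C_\rho(j_b-j_a)\big]_{1\le a<b\le 2k},\qquad j_1<\dots<j_{2k}.
\end{equation}
Its existence follows from Proposition \ref{ref}. Define
\begin{align*}
\mathsf H_{1,\rho}&=\big\{j:\ (s_j,s_{j+1})\text{ or }(s_{j+1},s_{j+2})\text{ equals }(-1)^j(1,-1)\big\},\\
\mathsf H_{4,\rho}&=\big\{j:\ (s_j,s_{j+1})=(1,-1)\big\}.
\end{align*}
Let $\mathsf H_{2,\rho}$ be the determinantal process on $\Z$ with kernel $\sin(\pi\rho(a-b))/(\pi(a-b))$. Finally, define the bulk and the function $\rho(\xi)\in(0,1)$ by
\begin{equation}\label{rho}
\frac{1-y}{1+y}<\xi<\frac{1+y}{1-y},\qquad 2y\cos\pi\rho(\xi)=1+x-\frac{1-x}{\xi}.
\end{equation}

\begin{theorem}\label{main}
Let $\beta\in\{1,2,4\}$. Suppose that $p$ has finite moments of all orders and that $p_kp_{k+1}>0$ for some $k$. Then for every finite $S\subset\Z$ and every interval $[\xi_1,\xi_2]$ in the bulk,
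\[
\frac1N\#\big\{j\in[\xi_1N,\xi_2N]\cap\Z:\ j+S\subset H\big\}\longrightarrow\int_{\xi_1}^{\xi_2}\PP\big(S\subset\mathsf H_{\beta,\rho(\xi)}\big)\,d\xi
\]
in probability as $N\to\infty$.
\end{theorem}

Thus all averaged bulk correlations depend only on the symmetry class and the mean of the entries. No closeness to the geometric law is assumed.

The proof uses neither Dyson dynamics nor moment matching. We show that $P$ nearly satisfies the detailed balance relation of $Q$, and that this determines the local statistics. The second step is related to the characterizations of the continuous sine processes by loop equations \cite{BH} and by conditional measures \cite{KM,As}, but does not use them.

\subsection{Organization of the article}
Section \ref{s2} collects exact formulas and computes the limit for geometric entries. Approximate detailed balance is proved in Section \ref{s3}, which is the only place where independence enters. Section \ref{s4} deduces a local law and a local Gibbs property. In Section \ref{s5} we compare correlation functions by exchanging particles between two samples, and give examples. Section \ref{s6} lists what remains open.

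\section{Exact formulas and the geometric case}\label{s2}

\subsection{Adding and removing a box}
Let $\oa_e=\partial/\partial v_e$, so that $\oa_e^\dagger$ is multiplication by $v_e$. Write $\lambda^i$ for $\lambda$ with a box added in row $i$. Sums over $(\lambda,i)$ are restricted to pairs for which $\lambda^i$ is a partition. Put
\[
w_i^\pm(\lambda)=\prod_{j\ne i}\Big(1\pm\frac{\tau}{h_i-h_j}\Big)\ge0,\qquad
r_i^+=\frac{h_i+\sigma}\sigma\,w_i^+,\qquad r_i^-=\frac{h_i}\sigma\,w_i^- .
\]
Note that $w_i^+=0$ if $\lambda_i=\lambda_{i-1}$, and $w_i^-=0$ if $i<n$ and $\lambda_i=\lambda_{i+1}$.

The reproducing kernel of $\F_\lambda$ on the diagonal is $C_\lambda(Z)/|\lambda|!$ \cite{FK}. Here $C_\lambda(Z)$ is the Jack polynomial with parameter $2/\beta$ in the squared singular values of $Z\in V$, normalised by $\sum_{|\lambda|=k}C_\lambda(Z)=\|Z\|^{2k}$. The Pieri rule \cite{La} reads
\[
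\|Z\|^2\frac{C_\lambda(Z)}{|\lambda|!}=\sum_i r_i^-(\lambda^i)\frac{C_{\lambda^i}(Z)}{(|\lambda|+1)!}.
\]
The left side is the kernel of $\sum_e\oa_e^\dagger\Pi_\lambda\oa_e$. This gives the first of the identities
\begin{equation}\label{rates}
\sum_e\Pi_{\lambda^i}\oa_e^\dagger\Pi_\lambda\oa_e=r_i^-(\lambda^i)\Pi_{\lambda^i},\qquad
\sum_e\oa_e\Pi_{\lambda^i}\oa_e^\dagger\Pi_\lambda=r_i^+(\lambda)\Pi_\lambda .
\end{equation}
The second sum is a multiple of $\Pi_\lambda$ by Schur's lemma, and has the same trace as the first. Its value follows from $r_i^-(\lambda^i)\dim\F_{\lambda^i}=r_i^+(\lambda)\dim\F_\lambda$, which is read off from \eqref{Q}. The latter relation is the detailed balance
\begin{equation}\label{db}
Q(\lambda^i)r_i^-(\lambda^i)=xQ(\lambda)r_i^+(\lambda).
\end{equation}

\subsection{A common configuration space}
For $\beta=1,4$ the set $H$ is subject to a parity or spacing constraint, which we now remove. For a finite set $X$ write $\Delta(X)=\prod_{h<h'\in X}(h'-h)$. On $N$-point subsets of $\Z_{\ge0}$ let
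\[
\tilde Q(X)\propto\Delta(X)\prod_{h\in X}y^h\quad(\beta=1,4),\qquad
\tilde Q(X)\propto\Delta(X)^2\prod_{h\in X}y^{2h}\quad(\beta=2).
\]
Write $X=\{\nu_i+N-i\}$ with $\nu$ a partition. Define $\lambda(X)$ by $\lambda_i=\lfloor\nu_i/2\rfloor$, $\nu_i$, $\nu_{2i}$ for $\beta=1,2,4$ respectively.

This map sends $\tilde Q$ to $Q$. Indeed, for $\beta=1,4$ we have $\tilde Q\propto s_\nu(y,\dots,y)$. A fibre of the map consists of all $\nu$ obtained from the highest weight of $\F_\lambda$ by adding a vertical ($\beta=1$) or horizontal ($\beta=4$) strip, so the Pieri rules for Schur functions apply.

With $f=P/Q$, we may therefore realise the discrete Wigner ensemble as $\lambda(X)$, where $X$ has law
\[
\tilde P(X)=f(\lambda(X))\,\tilde Q(X).
\]
Introduce the spins $s_j(X)=(-1)^{\#\{h\in X:\,h<j\}}$, so that $X=\{j:s_j\ne s_{j+1}\}$. For $\beta=1,4$, the set $H$ is obtained from these spins by the rule defining $\mathsf H_{\beta,\rho}$.

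\subsection{The bulk limit for geometric entries}
The next result is a variant of known ones. Lattice gases with $\beta=1$ go back to Gaudin \cite{Ga}, Pfaffian spin correlations are used in \cite{TZ}, and the contour argument follows \cite{Ok}. We include a proof, based on a rank one formula of the kind in \cite{BS,LSYF}, because we need it in spin form.

\begin{proposition}\label{ref}
Let $X$ have law $\tilde Q$, and let $j/N\to\xi$ in the bulk. If $\beta=2$, then $X-j$ converges in law to $\mathsf H_{2,\rho(\xi)}$. If $\beta=1,4$ and $N$ is even, the even moments of $(s_{j+\cdot}(X))$ converge to \eqref{spin} with $\rho=\rho(\xi)$.
\end{proposition}

\begin{proof}
Let $\HH\subset\ell^2(\Z_{\ge0})$ be spanned by $f_l(h)=y^hh^{l-1}$, $1\le l\le N$, and let $\KK$ be the orthogonal projection on $\HH$. For $\beta=2$ this is the correlation kernel. Generating functions identify $\HH$ with the orthogonal complement, in the Hardy space, of the multiples of $B(\zeta)=((\zeta-y)/(1-y\zeta))^N$. Hence
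\begin{equation}\label{gen}
\sum_{a,b}\KK(a,b)\zeta^a\omega^b=\frac{1-B(\zeta)B(\omega)}{1-\zeta\omega},\qquad|\zeta|,|\omega|<1/y .
\end{equation}

The function $N^{-1}\log|B(\zeta)\zeta^{-j}|$ vanishes on the unit circle. Its radial derivative at $e^{\ii k}$ is $d(k)=(1-x)|1-ye^{\ii k}|^{-2}-j/N$, which is positive exactly for $|k|<\pi\rho(j/N)$. For a small fixed $\delta>0$, let $\Gamma$ be the contour $\zeta=(1-\delta d(k))e^{\ii k}$. On $\Gamma$ we have $|B(\zeta)\zeta^{-j}|\le e^{-cNd(k)^2}$. Moreover $\Gamma$ crosses the unit circle transversally, so $(1-\zeta\omega)^{-1}$ is integrable on $\Gamma\times\Gamma$, uniformly in $N$.

Extract coefficients in \eqref{gen} on $\Gamma\times\Gamma$, with $a-j$ and $b-j$ fixed. The term containing $B$ tends to zero. In the other term the $\zeta$ integral equals $\omega^a$ if $|\omega|<1$ and $0$ if $|\omega|>1$. Thus
\begin{equation}\label{sine}
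\KK(a,b)\to\frac{\sin\pi\rho(a-b)}{\pi(a-b)},
\end{equation}
which settles $\beta=2$.

Now let $\beta=1,4$. Put $\epsilon g(a)=\sum_h\sgn(h-a)g(h)$ and $M=[\langle f_l,\epsilon f_{l'}\rangle]$. Let $\phi(a)$ be the vector with entries $\sum_h\sgn(h-a+\frac12)f_l(h)$, and let $R(a,b)=\phi(a)^\top M^{-1}\phi(b)$.

For distinct reals $t_i$, the Pfaffian $\Pf[\sgn(t_l-t_i)]$ is the sign of the permutation that sorts them. Apply this to $j_1-\frac12,\dots,j_{2k}-\frac12$ followed by the points of $X$ in increasing order. Summing over $X$ by the minor summation formula \cite{IW}, and taking a Schur complement, gives
\begin{equation}\label{pf}
\E\,s_{j_1}\cdots s_{j_{2k}}=\Pf\big[1+R(j_a,j_b)\big]_{a<b}.
\end{equation}
From the definition of $\phi$,
\begin{equation}\label{rec}
R(a,b)+R(a+1,b)-R(a,b+1)-R(a+1,b+1)=4\mathcal S(a,b),
\end{equation}
where $\mathcal S(a,b)=\sum_{l,l'}\epsilon f_l(a)(M^{-1})_{ll'}f_{l'}(b)$. Since $M$ is invertible, $\mathcal S$ is the unique kernel with rows in $\HH$ which acts as the identity on $\epsilon\HH$.

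Let $u=\KK[(-1)^h]$ and $v=1-\KK[1]$. By \eqref{gen} and since $N$ is even, their generating functions are $(1-B)/(1+\zeta)$ and $B/(1-\zeta)$. In particular $\sum_h u(h)=0$. We claim that
\begin{equation}\label{rank1}
\mathcal S(a,b)=\KK(a,b)-v(a)u(b).
\end{equation}
For $g\in\HH$, the function $F(a)=\sum_{h\ge a}g(h)$ lies in $\HH$. We have $\epsilon g=g_1-F(0)$, where $g_1(a)=F(a)+F(a+1)$ also lies in $\HH$, and $\langle u,g_1\rangle=\sum_a(-1)^ag_1(a)=F(0)$. So the right side of \eqref{rank1} maps $g_1$ to $g_1-F(0)v$, and maps $1$ to $1-v$. It therefore fixes $\epsilon g$, which proves the claim.

Since $\Gamma$ encloses $-1$ but not $1$, integration over $\Gamma$ shows that $u(b),v(a)\to0$. Hence $\mathcal S$ has the limit \eqref{sine}. As $R$ is antisymmetric, \eqref{rec} determines $R(a,a+r)$ by induction on $r$. The limit is $C_\rho(r)-1$, because $C_\rho(0)=1$, $C_\rho(1)=1-2\rho$ and $C_\rho(r-1)-C_\rho(r+1)=4\sin(\pi\rho r)/(\pi r)$. Substitution in \eqref{pf} completes the proof.
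\end{proof}

\section{Approximate detailed balance}\label{s3}

In this section we show that $P$ satisfies \eqref{db} approximately. Write $\langle O\rangle=\E\langle m|O|m\rangle$. This expectation factorises over operators that act on different entries $e$. All expectations below are finite by the moment assumption.

Let $\ob$ be either $\oa$ or $\oa^\dagger$. Let $\os$ be an operator on a single entry, with polynomially bounded matrix elements, which changes the degree in the same way as $\ob$. For a function $\varphi(\lambda,\lambda')$ with values in $[-1,1]$, put
\[
\ob_e^\varphi=\sum_{\lambda,\lambda'}\varphi(\lambda,\lambda')\Pi_{\lambda'}\ob_e\Pi_\lambda .
\]

\begin{proposition}\label{key}
If $\langle\os^\dagger\ob\rangle=0$, then $\sum_e\langle\os_e^\dagger\ob_e^\varphi\rangle=o(N^2)$, uniformly in $\varphi$.
\end{proposition}

No regularity of $\varphi$ is assumed, so this is a statement on the scale of single boxes. Nevertheless, only moments of fixed order are needed to prove it.

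\begin{proof}
\emph{Step 1: left and right multiplication.}
The projection on $V$ of the basis tensor with indices $(a,b)$ is $c_{ab}v_e$ for one position $e$. Here $c_{ab}^2=1$ for $\beta=2$, and $c_{ab}^2=1/2$ for $a\ne b$ otherwise. Put $B_{ab}=c_{ab}\ob_e$ and $S_{ab}=c_{ab}\os_e$.

Let $\mathcal E$ be the space of $N\times N$ arrays $\chi=(\chi_{ab})$ with entries in $\F$. Define $\iota:\F\to\mathcal E$ and operators $L,R$ on $\mathcal E$ by
\[
(\iota\psi)_{ab}=B_{ab}\psi,\qquad(L\chi)_{ab}=\sum_{c,d}B_{ad}B_{cd}^\dagger\chi_{cb},\qquad(R\chi)_{ab}=\sum_{c,d}B_{cb}B_{cd}^\dagger\chi_{ad}.
\]
Both $L$ and $R$ are non-negative and preserve the degree.

Let the group act on $\mathcal E$ through $\F$ and through the two indices, the latter in the defining representation if $\ob=\oa$ and in its conjugate if $\ob=\oa^\dagger$. Then $\iota$, $L$ and $R$ commute with the group. Up to scalar factors and additive constants, $\sum_dB_{ad}B_{cd}^\dagger$ and $\sum_cB_{cb}B_{cd}^\dagger$ are Lie algebra generators. So $L$ and $R$ also commute with each $\Pi_{\lambda'}$ acting entrywise.

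The commutators satisfy $\sum_c[B_{cd}^\dagger,B_{cb}]=\kappa\delta_{bd}$ and $\sum_d[B_{cd}^\dagger,B_{ad}]=\kappa\delta_{ac}$ with the same constant $\kappa$. Hence
\[
(L\iota\psi)_{ab}=\sum_{c,d}B_{ad}B_{cb}B_{cd}^\dagger\psi+\kappa B_{ab}\psi=(R\iota\psi)_{ab}.
\]

Let $\mathcal P_\lambda$ be the projection on the isotypic component of $\mathcal E$ of type $\F_\lambda$, so that $\mathcal P_\lambda\iota=\iota\Pi_\lambda$. Then $\Phi=\sum\varphi(\lambda,\lambda')\Pi_{\lambda'}\mathcal P_\lambda$ is a self-adjoint contraction commuting with $L$ and $R$. With $\mathbf s=(S_{ab}|m\rangle)$ and $\mathbf w=\Phi\iota|m\rangle$ we obtain
\begin{equation}\label{w}
\sum_e\langle\os_e^\dagger\ob_e^\varphi\rangle=\E\langle\mathbf s,\mathbf w\rangle,\qquad(L-R)\mathbf w=0,\qquad\E\|\mathbf w\|^2\le CN^2 .
\end{equation}

Also $\langle\chi,L\chi\rangle=\sum_{b,d}\|\sum_aB_{ad}^\dagger\chi_{ab}\|^2$. Keeping the terms $d=b$ and using Cauchy--Schwarz gives $|\langle\chi,\iota\psi\rangle|^2\le N\langle\chi,L\chi\rangle$ for unit vectors $\psi$. Replacing $\chi$ by $\Phi\chi$, we get
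\begin{equation}\label{cs}
|\langle\chi,\mathbf w\rangle|^2\le N\langle\chi,L\chi\rangle .
\end{equation}

\emph{Step 2: moments.}
Let $W$ be a word with $k$ letters $L$ and $l$ letters $R$. We claim that
\begin{equation}\label{mom}
N^{-k-l-2}\,\E\langle\mathbf s,W\mathbf s\rangle\to c_0\,\E T^k\,\E T^l ,
\end{equation}
where $c_0\ge0$, and $T\ge0$ is a bounded random variable with no atom except possibly at $0$.

Expand $\E\langle\mathbf s,W\mathbf s\rangle$. Each term has $S_{a_0b_0}^\dagger$ on the left and $S_{a_kb_l}$ on the right. Between them stand the pairs $B_{a_{j-1}d_j}B_{a_jd_j}^\dagger$, $j=1,\dots,k$, and the pairs $B_{c_jb_{j-1}}B_{c_jb_j}^\dagger$, $j=1,\dots,l$, interleaved according to $W$. The positions of the factors are the steps of the closed walk
\[
b_0,a_0,d_1,a_1,\dots,d_k,a_k,b_l,c_l,b_{l-1},\dots,c_1,b_0
\]
of length $2(k+l+1)$. For $\beta=2$, row and column indices count as different vertices.

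The terms are uniformly bounded, and they vanish if some edge is used only once. So, up to $O(N^{k+l+1})$, only walks which traverse each edge of a tree with $k+l+2$ vertices exactly twice contribute.

If $S^\dagger_{a_0b_0}$ shares its edge with a factor $B$ or $B^\dagger$, the term contains $\langle\os^\dagger\ob\rangle=0$ or $\langle\os^\dagger\ob^\dagger\rangle=0$. Otherwise it shares its edge with $S_{a_kb_l}$. Then $a_k=a_0$ and $b_l=b_0$, and the two halves of the walk trace disjoint rooted plane trees with $k$ and $l$ edges.

In these trees, an edge leading down to a vertex of odd depth has weight $\gamma_1=c_{12}^2\langle\ob\ob^\dagger\rangle$. Every other edge has weight $\gamma_2=c_{12}^2\langle\ob^\dagger\ob\rangle$. Both weights are positive. For $k\ge1$, the sum over plane trees with $k$ edges is the Narayana polynomial
\[
\sum_{j=1}^k\frac1k\binom kj\binom k{j-1}\gamma_1^j\gamma_2^{k-j}.
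\]
This is the $k$th moment of a Marchenko--Pastur law, which proves \eqref{mom}.

\emph{Step 3: conclusion.}
Let $g$ be a real polynomial with $g(0)=0$, and put $\mathbf s_1=g(L/N)\mathbf s$ and $\mathbf s_2=\mathbf s-\mathbf s_1$. Let $T'$ be an independent copy of $T$.

By \eqref{mom}, the expected spectral measure of $(L-R)/N$ in the vector $\mathbf s_1/N$ converges in moments to $c_0\E[g(T)^2\delta_{T-T'}]$. The limit has compact support, so the convergence is also weak. The limit has no atom at $0$. Hence the projection of $\mathbf s_1$ on $\ker(L-R)$ has expected squared norm $o(N^2)$, and \eqref{w} gives $\E|\langle\mathbf s_1,\mathbf w\rangle|=o(N^2)$.

By \eqref{cs} and \eqref{mom},
\[
\limsup_N N^{-4}\,\E|\langle\mathbf s_2,\mathbf w\rangle|^2\le c_0\,\E\big[T(1-g(T))^2\big],
\]
which is arbitrarily small for suitable $g$. Neither bound depends on $\varphi$.
\end{proof}

\begin{coro}\label{balance}
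Let $J_i(\lambda)=P(\lambda^i)r_i^-(\lambda^i)-xP(\lambda)r_i^+(\lambda)$. Then
\[
\mathcal J:=\sum_{\lambda,i}|J_i(\lambda)|=o(N^2).
\]
\end{coro}

\begin{proof}
Put $\mathsf W_e=\sum_{\lambda,i}\sgn(J_i(\lambda))\Pi_{\lambda^i}\oa_e^\dagger\Pi_\lambda$. By \eqref{rates},
\[
\mathcal J=\sum_e\langle\mathsf W_e\oa_e\rangle-x\sum_e\langle\oa_e\mathsf W_e\rangle .
\]
Choose $k$ with $p_kp_{k+1}>0$ and let $\ot=|k\rangle\langle k+1|$. Conditioning on the entries other than $m_e$ gives the exact identity
\begin{equation}\label{ibp}
p_k\langle\mathsf W_e\ot_e\rangle=p_{k+1}\langle\ot_e\mathsf W_e\rangle .
\end{equation}

Let $\alpha_1=p_{k+1}\sqrt{k+1}/\mu$ and $\alpha_2=p_k\sqrt{k+1}/(1+\mu)$. The pairs $(\ob,\os)=(\oa,\ot-\alpha_1\oa)$ and $(\oa^\dagger,\ot^\dagger-\alpha_2\oa^\dagger)$ both satisfy $\langle\os^\dagger\ob\rangle=0$. Apply Proposition \ref{key} to them, with $\ob_e^\varphi=\mathsf W_e^\dagger$ and $\ob_e^\varphi=\mathsf W_e$ respectively. This yields
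\[
\sum_e\langle\mathsf W_e\ot_e\rangle=\alpha_1\sum_e\langle\mathsf W_e\oa_e\rangle+o(N^2),\qquad
\sum_e\langle\ot_e\mathsf W_e\rangle=\alpha_2\sum_e\langle\oa_e\mathsf W_e\rangle+o(N^2).
\]
Since $p_{k+1}\alpha_2=xp_k\alpha_1$, the result follows from \eqref{ibp}.
\end{proof}

\section{Local law and local Gibbs property}\label{s4}

Fix $\xi_1<\xi_2$ in the bulk. Let $X$ have law $\tilde P$, and let $t$ be an independent uniform point of the real interval $[\xi_1N,\xi_2N]$. For $K\ge1$ put
\[
I=\Z\cap[t-K,t+K],\qquad\mathfrak g_X(z)=\sum_{h\in X}\frac1{z-h}.
\]
Limits in this section are taken first as $N\to\infty$, in the sense of $\limsup$, and then as $K\to\infty$.

\subsection{The local law}
The proof is an approximate form of the Nekrasov equation of \cite{BGG}.

\begin{proposition}\label{law}
For each $\zeta$ with $\im\zeta>0$,
\[
\mathfrak g_X(t+K\zeta)+\log y+\ii\pi\rho(t/N)\to0\quad\text{in probability}.
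\]
\end{proposition}

\begin{proof}
Introduce
\begin{align*}
G(z)&=\prod_j\Big(1-\frac\tau{z-h_j}\Big)=1-\sum_j\frac{\tau w_j^-}{z-h_j},\\
\tilde G(z)&=\prod_j\Big(1+\frac\tau{z-\sigma-h_j}\Big)=1+\sum_j\frac{\tau w_j^+}{z-\sigma-h_j},
\end{align*}
and $Y=G+x\tilde G-1-x$. Expansion at infinity gives $\tau\sum_jw_j^\pm=N$.

Let $z=s+\ii\eta$ with $\eta$ large. We have $\log G(z)=-\sum_j\int_{h_j}^{h_j+\tau}(z-r)^{-1}dr$, and these intervals do not overlap. So $\vartheta=\im\log G$ lies in $(0,\pi)$, and
\begin{equation}\label{GG}
\int_{\mathbb R}\vartheta\,ds=\pi N,\qquad
G\tilde G=\prod_j\Big(1+\frac{\tau(\sigma-\tau)}{(z-h_j)(z-h_j-\sigma)}\Big)=1+O(\vartheta/\eta).
\end{equation}
Here we used $\sum_j|z-h_j|^{-2}\le C\vartheta/\eta$. The counting function of $X$ differs by $O(1)$ from the distribution function of Lebesgue measure on these intervals. Hence
\begin{equation}\label{gG}
\mathfrak g_X(z)=-\log G(z)+O(1/\eta).
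\end{equation}

\emph{Step 1: a test function.}
Let $\psi$ be $\sqrt\eta\log(|G|/y)$ truncated to $[-1,1]$. Adding a box changes $\log G$ by $O(\eta^{-2})$, and so changes $\psi$ by $O(\eta^{-3/2})$. We claim that
\begin{equation}\label{pt}
|\im Y|\le\psi\im Y+C\vartheta/\sqrt\eta .
\end{equation}

If $|G|\ge ye^{-1/\sqrt\eta}$, then \eqref{GG} gives $\im Y=(|G|-x/|G|)\sin\vartheta+O(\vartheta/\eta)$. The main term is non-negative when $\psi=1$, and is $O(\vartheta/\sqrt\eta)$ otherwise.

If $|G|<ye^{-1/\sqrt\eta}$, then $\psi=-1$ and $|\tilde G|\ge1/y$. Now $\im Y=(x-|\tilde G|^{-2})\im\tilde G+O(\vartheta/\eta)$, and the main term is non-positive because $\im\tilde G\le0$. This proves \eqref{pt}.

\emph{Step 2: the imaginary part of $Y$.}
With $\pi_z(h)=\eta/|z-h|^2$ we have
\[
\im Y=\tau\sum_j\big(w_j^-\pi_z(h_j)-xw_j^+\pi_z(h_j+\sigma)\big).
\]
A term with $w_j^-\ne0$ corresponds either to a removable box or to $h_n=0$. Re-indexing the former gives
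\[
\E[\psi\im Y]=\tau\sum_{\lambda,i}\pi_z(h_i+\sigma)\Big(\frac{\sigma J_i(\lambda)}{h_i+\sigma}\psi(\lambda^i)+xP(\lambda)w_i^+(\lambda)\big(\psi(\lambda^i)-\psi(\lambda)\big)\Big)+O(N\pi_z(0)).
\]

Fix $0<\varepsilon<\xi_1/2$ and integrate over $s\ge\varepsilon N$. The integral of $\pi_z(h)$ is at most $\pi$, and at most $2\eta/(\varepsilon N)$ if $h\le\varepsilon N/2$. We also have the trivial bound $\sum_{\lambda,i}\sigma|J_i(\lambda)|/(h_i+\sigma)\le2n$. Together with \eqref{GG} and \eqref{pt} this gives
\begin{equation}\label{L1}
\frac1N\,\E\int_{\varepsilon N}^\infty|\im Y(s+\ii\eta)|\,ds\le C\Big(\frac{\mathcal J}{\varepsilon N^2}+\frac\eta{\varepsilon N}+\frac1{\sqrt\eta}\Big).
\end{equation}

\emph{Step 3: recovering $Y$.}
Now take $z=t+K\zeta$ and $\eta=\frac12K\im\zeta$. The right side of \eqref{L1} tends to zero by Corollary \ref{balance}. We have
\[
Y(z)=\frac1\pi\int_{\mathbb R}\frac{\im Y(s+\ii\eta)}{s+\ii\eta-z}\,ds .
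\]
By Kolmogorov's weak type inequality, the Cauchy integral of $F\in L^1$ exceeds $\delta$ in modulus on a subset of any horizontal line of measure at most $C\|F\|_1/\delta$. So the part $s\ge\varepsilon N$ tends to zero in probability.

The function $\im Y(\cdot+\ii\eta)$ has integral $\pi(1-x)N$ and $L^1$ norm at most $2\pi N$. Of this norm only $O(\eta/\varepsilon)$ lies in $s<-\varepsilon N$. By \eqref{L1}, the part $s<\varepsilon N$ is therefore $-(1-x)N/t+O(\varepsilon)+o(1)$ in probability.

As $\varepsilon$ is arbitrary, \eqref{rho} and \eqref{GG} give
\[
G+x\tilde G=2y\cos\pi\rho(t/N)+o(1),\qquad G\cdot x\tilde G=y^2+o(1)
\]
in probability. Since $\im G>0$, it follows that $G=ye^{\ii\pi\rho(t/N)}+o(1)$. Now apply \eqref{gG}.
\end{proof}

\subsection{Resampling a window}
Let $\hat X$ agree with $X$ outside $I$, and let $\hat X\cap I$ be drawn from the conditional law of $\tilde Q$ given this exterior. The following is a one-block estimate in the sense of \cite{GPV}.

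\begin{proposition}\label{gibbs}
The total variation distance between $(t,X)$ and $(t,\hat X)$ tends to zero.
\end{proposition}

\begin{proof}
Call an exterior $X\setminus I$ good if $|\mathfrak g_{X\setminus I}(t+\ii K)|\le|\log y|+\pi+4$. The points in $I$ contribute at most $3$ to $|\mathfrak g_X(t+\ii K)|$. So by Proposition \ref{law} the exterior is good with probability tending to one.

Fix a good exterior. Then $\sum_{h\in X\setminus I}(s-h)^{-1}=O_K(1)$ for $s\in I$. Hence the $\tilde Q$-weights of the configurations with this exterior agree up to a factor $C_K$. These configurations are connected by steps $X\to X^+$ which move one particle one site to the right inside $I$. Their contribution to the total variation distance is thus at most
\begin{equation}\label{tv}
C_K\sum_{X\to X^+}\tilde Q(X)\,|f(\lambda(X^+))-f(\lambda(X))|.
\end{equation}

A step either preserves $\lambda$ or changes it to some $\lambda^i$ with $|h_i-t|\le K+1$. Given $X$ and $i$, there is at most one step of the second kind. For such a step every factor of $w_i^+$ is at least $1/3$. By goodness and \eqref{gG},
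\[
\log w_i^+=\tau\sum_{j\ne i}(h_i-h_j)^{-1}+O(1)=O_K(1),
\]
so $r_i^+\ge c_KN$.

By \eqref{db}, $|J_i(\lambda)|=xQ(\lambda)r_i^+(\lambda)|f(\lambda^i)-f(\lambda)|$. The sum of \eqref{tv} over good exteriors is therefore at most
\[
\frac{C_K}N\sum_{\lambda,i}|J_i(\lambda)|\,\mathbf 1_{|h_i-t|\le K+1}.
\]
Its average over $t$ is at most $C_K\mathcal J/N^2$, which tends to zero as $N\to\infty$.
\end{proof}

\section{Comparison of the correlation functions}\label{s5}

Let $X'$ be an independent sample of $\tilde Q$. If $\beta=1$ and $N$ is odd, take it with $N+1$ particles. Proposition \ref{law} applies to $X'$ as well, since the geometric law satisfies our assumptions.

Choose $K=K_N\to\infty$ with $K=o(N)$, so slowly that Propositions \ref{law} and \ref{gibbs} hold along this sequence, for all $\zeta\in\mathbb Q+\ii\mathbb Q_{>0}$. For the comparison we may then replace $X$ by $\hat X$. Thus, given $t$ and the two exteriors, $X\cap I$ and $X'\cap I$ are independent and have the conditional laws of $\tilde Q$. Moreover,
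\begin{equation}\label{same}
\mathfrak g_X(t+K\zeta)-\mathfrak g_{X'}(t+K\zeta)\to0,\qquad\zeta\in\mathbb Q+\ii\mathbb Q_{>0},
\end{equation}
in probability. The two exteriors differ through the potential
\[
U(s)=\sum_{h\in X\setminus I}\log|s-h|-\sum_{h\in X'\setminus I}\log|s-h|,\qquad s\in I .
\]

\subsection{A perturbation of small rank}
For $Z\subset I$, a positive function $w$ on $Z$ and $k\le|Z|$, let $\KK[w,k]$ be the orthogonal projection of $\ell^2(Z)$ on $\{wg:\deg g<k\}$. It is the correlation kernel of the $k$-point ensemble with weight $\Delta(A)^2\prod_{s\in A}w(s)^2$. The next proof absorbs a change of weight into a polynomial, a device familiar from the study of Christoffel functions \cite{To}.

\begin{proposition}\label{rank}
Suppose that \eqref{same} holds for a deterministic sequence $(X,X',t,K)$ with $K\to\infty$. Then $|X\cap I|-|X'\cap I|=o(K)$. Moreover, for any $Z$, $w$, $k$, $k'$ as above with $k-k'=o(K)$,
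\[
\big\|\KK[e^Uw,k]-\KK[w,k']\big\|_{\rm HS}^2=o(K).
\]
\end{proposition}

\begin{proof}
Let $\varkappa=K^{-1}\big(\sum_{h\in X}\delta_{(h-t)/K}-\sum_{h\in X'}\delta_{(h-t)/K}\big)$. Its total variation on an interval of length $\ell$ is at most $\ell+1/K$. By \eqref{same}, $\int(\zeta-s)^{-1}d\varkappa(s)\to0$. So every vague limit of $\varkappa$ has a bounded density with vanishing Poisson integral, and is zero. This gives the first assertion.

Fix $0<\varepsilon<1$ and put
\[
\Psi(\zeta)=\int_{|s|>1+\varepsilon}\log(1-\zeta/s)\,d\varkappa(s),\qquad|\zeta|<1+\varepsilon .
\]
The function $\Psi''$ is locally bounded, uniformly along the sequence. By \eqref{same} and the vague convergence, $\Psi'\to0$ at the rational points of the upper half disc. By Vitali's theorem and $\Psi(0)=0$, we get $\Psi\to0$ uniformly on $|\zeta|\le1+\varepsilon/2$.

Thus $|e^{K\Psi}|=e^{o(K)}$ on this disc. By Cauchy's estimate, the Taylor polynomial of $e^{K\Psi}$ of degree $\lceil\varepsilon K\rceil$ approximates it on $[-1,1]$ with relative error at most $C_\varepsilon e^{o(K)}(1+\varepsilon/2)^{-\varepsilon K}=o(1)$.

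There are at most $2\varepsilon K+2$ sites with $K<|h-t|\le(1+\varepsilon)K$, and they contribute a rational factor to $e^U$. Hence, uniformly on $I$,
\[
e^U=(1+o(1))\,g_1/g_2 ,
\]
where $g_1,g_2$ are real polynomials of degree at most $D=\lceil3\varepsilon K\rceil+3$ without zeros in $I$.

Dropping the factor $1+o(1)$ changes the first projection by $o(1)$ in operator norm, and so by $o(K)$ in squared Hilbert--Schmidt norm. After this change, both ranges contain $\{wg_1g:\deg g<\min(k,k')-D\}$. The two projections then differ by an operator of norm at most one and rank at most $2D+|k-k'|$. Finally let $\varepsilon\to0$.
\end{proof}

\subsection{The case $\beta=2$}
Condition on $t$ and both exteriors. Take $Z=I$ and $w(s)=y^s\prod_{h\in X'\setminus I}|s-h|$. Then $X\cap Z$ and $X'\cap Z$ are determinantal, with kernels
\begin{equation}\label{two}
\KK_1=\KK[e^Uw,k],\qquad\KK_2=\KK[w,k'],\qquad k-k'=|X\cap I|-|X'\cap I| .
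\end{equation}

\subsection{The cases $\beta=1,4$}
A single window is now Pfaffian, and we avoid having to control its kernel. Instead we superimpose the two samples, as in the classical relations between orthogonal and unitary ensembles \cite{FR}, and ask which particle came from which sample.

Condition on $t$, on both exteriors, on $X\cap X'\cap I$, and on the set $Z$ of sites of $I$ occupied by exactly one sample. What remains random is the splitting of $Z$ into $A=X\cap Z$ and $A'=X'\cap Z$. The sizes $k,k'$ of these sets are fixed. The factors $y^h$ and the interactions with doubly occupied sites do not depend on the splitting. Its law is therefore proportional to
\[
\Delta(A)\Delta(A')\prod_{s\in A}e^{U(s)} .
\]

With $D_Z(s)=\prod_{s'\in Z\setminus\{s\}}|s-s'|$ we have $\Delta(A')=\Delta(Z)\Delta(A)/\prod_{s\in A}D_Z(s)$. The same holds with $A$ and $A'$ interchanged. So $A$ and $A'$ have laws proportional to
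\[
\Delta(A)^2\prod_{s\in A}\frac{e^{U(s)}}{D_Z(s)}\qquad\text{and}\qquad\Delta(A')^2\prod_{s\in A'}\frac{e^{-U(s)}}{D_Z(s)} .
\]
Both are determinantal, and \eqref{two} holds again, now with $w=(e^UD_Z)^{-1/2}$.

\subsection{Proof of Theorem \ref{main}}
In all three cases, Proposition \ref{rank}, applied along almost surely convergent subsequences in \eqref{same}, shows that $K^{-1}\|\KK_1-\KK_2\|^2_{\rm HS}\to0$ in probability. This quantity is also bounded.

Let $j+S\subset I$. The conditional probabilities of $j+S\subset X$ and of $j+S\subset X'$ either both vanish, or are the principal minors of $\KK_1$ and $\KK_2$ on $(j+S)\cap Z$. The entries of these kernels are bounded by one. By Cauchy--Schwarz, the sum over $j$ of the absolute differences is at most $C_S\sqrt K\,\|\KK_1-\KK_2\|_{\rm HS}$, whose expectation is $o(K)$.

Divide by $2K$, average over $t$, and return from $\hat X$ to $X$ by Proposition \ref{gibbs}. Proposition \ref{ref} and dominated convergence then give, for $X$ with law $\tilde P$,
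\begin{equation}\label{mean}
\frac1N\sum_{j\in[\xi_1N,\xi_2N]}\PP(j+S\subset X)\to\int_{\xi_1}^{\xi_2}\PP(S\subset\mathsf X_{\rho(\xi)})\,d\xi .
\end{equation}
Here $\mathsf X_\rho=\mathsf H_{2,\rho}$ for $\beta=2$. Otherwise $\mathsf X_\rho=\{j:s_j\ne s_{j+1}\}$, with the spins of \eqref{spin}. Since $S$ and the interval are arbitrary, \eqref{mean} extends to any local function of $X-j$ multiplied by a continuous function of $j/N$.

It remains to pass from $X$ to $H$, and from expectations to convergence in probability. For a fixed integer $\ell$ write
\[
\frac1\ell\sum_{i=0}^{\ell-1}\mathbf 1_{j+i+S\subset H}=F_j\pm F_j' .
\]
For $\beta=1,4$, the terms $F_j$ and $F_j'$ are the translates by $j$ of a fixed even and a fixed odd polynomial in the spins. The sign is $(-1)^j$ for $\beta=1$ and $+$ for $\beta=4$. For $\beta=2$ we take $F_j'=0$.

Even polynomials in the spins are local functions of $X$. So the extension of \eqref{mean} applies to
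\begin{equation}\label{var}
\big(F_j-\PP(S\subset\mathsf H_{\beta,\rho(j/N)})\big)^2+(F_j')^2 .
\end{equation}
Under the limiting law, $F_0$ has mean $\PP(S\subset\mathsf H_{\beta,\rho})$.

We have $C_\rho(r)\to0$ as $r\to\infty$. By \eqref{spin}, two distant even monomials are therefore asymptotically uncorrelated, and the product of two distant odd monomials has mean tending to zero. For $\beta=2$, decorrelation follows from the decay of the sine kernel.

Hence the limit as $N\to\infty$ of the averaged expectation of \eqref{var} tends to zero as $\ell\to\infty$. Replacing indicators by their block averages changes the left side in Theorem \ref{main} by $O(\ell/N)$. The theorem follows. \qed

\subsection{Examples}
\begin{enumerate}
\item \emph{Bernoulli case.} Let $0<p_1=1-p_0<1$. Then $|m\rangle$ is the product of the edge variables of an Erd\H os--R\'enyi graph, which has loops for $\beta=1$ and is bipartite for $\beta=2$. The theorem holds with $x=p_1/(1+p_1)$.

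\item \emph{Zonal polynomial averages.} Let $Z\in V$ have independent, identically distributed, rotation invariant complex coordinates, with all moments finite and $\E|Z_e|^2=\mu>0$. Averaging the normalised coherent state at $Z$ over the phases gives a mixture of the states $|m\rangle$, in which the $m_e$ are independent Poisson variables of mean $|Z_e|^2$. Therefore
\[
P(\lambda)=\frac1{|\lambda|!}\,\E\big[e^{-\|Z\|^2}C_\lambda(Z)\big]
\]
is a discrete Wigner ensemble with all $p_k>0$, and the theorem applies. For Gaussian $Z$ this average is the classical integral which evaluates to \eqref{Q}.
\end{enumerate}

\section{Further remarks}\label{s6}

Theorem \ref{main} concerns the bulk, and it averages over position. Convergence at a fixed site, and Tracy--Widom limits for $h_1$, are not proved here. The assumption $p_kp_{k+1}>0$ is used only through \eqref{ibp}. We expect that it can be removed, even for constant entries. The theorem makes no claim about the RSK shape, whose agreement in law with \eqref{P} is special to geometric entries.

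The exponential lattice of \cite{LSYF} corresponds to entries with unequal means. In that setting the ratio $x$ in Corollary \ref{balance} depends on the position $e$. To recover a scalar detailed balance relation one would need a form of quantum ergodicity for the operators $L$ and $R$. We leave this extension open.

\end{document}
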